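\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage,hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\R{\mathbb R}\def\C{\mathbb C}
\def\A{\mathbb A}\def\V{\mathbb V}
\def\cA{\mathcal A}\def\cI{\mathcal I}\def\cL{\mathcal L}
\def\cO{\mathcal O}\def\cC{\mathcal C}\def\cN{\mathcal N}
\def\sA{\mathsf A}\def\sF{\mathsf F}\def\sK{\mathsf K}\def\sD{\mathsf D}
\def\fa{\mathfrak a}\def\fb{\mathfrak b}\def\fg{\mathfrak g}\def\fh{\mathfrak h}
\def\fk{\mathfrak k}\def\fl{\mathfrak l}\def\fm{\mathfrak m}\def\fn{\mathfrak n}
\def\fq{\mathfrak q}\def\fs{\mathfrak s}\def\fu{\mathfrak u}\def\fz{\mathfrak z}
\def\bO{\overline\Omega}
\newcommand{\Sp}{\mathrm{Sp}}\newcommand{\SL}{\mathrm{SL}}
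\newcommand{\GL}{\mathrm{GL}}\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Ind}{\mathrm{Ind}}\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Sym}{\mathrm{Sym}}\newcommand{\res}{\mathrm{res}}

\title{Cohomology of local systems on moduli spaces of abelian varieties and other arithmetic quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The cohomology of a congruence subgroup of a simply connected semisimple group, with coefficients in any algebraic representation, is computed by a finite complex of invariant forms on compact symmetric spaces, whose differential is given by residues of Eisenstein series. For the moduli space $\cA_g$ we make this complex explicit for all $g$ and all symplectic local systems. Its differential depends only on which central Rankin--Selberg values vanish. For $g=3$ we get closed formulas in every cohomological degree.
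\end{abstract}

\maketitle

\section{Introduction}
This paper expresses the individual cohomology groups of the symplectic local systems $\V_\lambda$ on the moduli space $\cA_g[N]$ in terms of discrete automorphic representations and residues of Eisenstein series. There is no restriction on the degree $g$, the level $N$ or the weight $\lambda$, and the action of $\Sp(2g,\Z/N\Z)$ is included. The result, Theorem~\ref{main}, holds for congruence subgroups of any simply connected semisimple group. For $\cA_g$ we evaluate all the residues, see Theorem~\ref{Ag}.

Bergstr\"om and Cl\'ery \cite{BC} obtain dimension formulas for Siegel modular forms of degree two and level two by removing the Eisenstein and endoscopic parts from an Euler characteristic. For singular $\lambda$ the Eisenstein part is delicate, and in weight three they assume a conjecture from \cite{BFG08}. On $\cA_2$ the individual groups are known for all $\lambda$ by Harder \cite{Har} and Petersen \cite{Pet}. For $g\ge3$, Ta\"ibi \cite{Tai} found the Euler characteristics and proved the conjecture of \cite{BFG14}. The individual groups are known for $\lambda=0$ and $g\le5$, by Hain \cite{Hain} and Ji--Payne \cite{JP}; see \cite{Deng,PP} for results on $\lambda=0$ in all degrees.

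For a general group, Franke \cite{Fr98} constructed a spectral sequence that starts from the discrete spectra of the Levi subgroups. It collapses for regular weights \cite{Fr98,LSch}. For singular weights the differentials were known on the summand containing the constant functions \cite{Fr08}, and in particular cases or ranges of degrees, see for example \cite{Gro,Mun,RS}. We show that Franke's filtration can be rearranged by parabolic rank, that the first differential is then given by residues, and that all higher differentials vanish.

The proof has three steps. In Section~\ref{local} we realize the archimedean component of each term of Franke's filtration as a standard $\mathcal D$-module on a smooth subvariety of the flag variety. Comparing these subvarieties, we prove in Section~\ref{poles} that the relevant Eisenstein series have only simple poles, with residues induced from square-integrable forms. In Section~\ref{coh} a Koszul complex replaces the space of automorphic forms by a finite complex of standard modules, and these by a diagram of compact symmetric spaces. For the constant functions this is the diagram of \cite{Fr08}, and the use of invariant forms to prove degeneration appears in that case in \cite[Proposition 3.3]{JP}.

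Section~\ref{aut} collects what we need about automorphic forms. Section~\ref{siegel} treats $\cA_g$. Section~\ref{examples} gives the formulas for $\cA_3$ and the Eisenstein cohomology needed in \cite{BC} for weight three. Sections~\ref{siegel} and \ref{three} use Arthur's classification \cite{Art} and inherit its hypotheses; the general theorem does not use it. We work with complex coefficients and do not determine the Galois action.

\section{Automorphic forms}\label{aut}
Until the end of Section~\ref{poles}, $G$ is any connected reductive group over $\Q$, because we will use induction on Levi subgroups. Fix a maximal split torus and a Cartan involution $\theta$ preserving it. Write $\fg=\fk\oplus\fs$ for the complex Cartan decomposition, $K=G_\C^\theta$ and $K_\infty=G(\R)^\theta$. The letter $P=MN$ denotes a rational parabolic subgroup containing the torus. Let $A_P$ be the identity component of the real points of the split centre of $M$, and $\fa_P$ the Lie algebra of $A_P/A_G$. Induction is normalized, and $\vee$ denotes the contragredient.

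We identify the abstract Cartan algebra $\fh$ with its dual by an invariant form that is positive on real weights. Fix a real weight $\Lambda$, trivial on $A_G$, with $\langle\Lambda,\alpha^\vee\rangle\in\Z_{>0}$ for all positive roots $\alpha$. Let $\sA$ be the space of automorphic forms on $A_GG(\Q)\backslash G(\A)$ with generalized infinitesimal character $\Lambda$. Since $\Lambda$ is regular, the completion of $Z(\fg)$ at $\Lambda$ is the ring $\cO$ of formal power series on $\fh$ centred at $\Lambda$. It acts on $\sA$.

A \emph{vertex} is a triple $v=(P,\Pi,\nu)$. Here $\Pi=\pi\otimes\Pi_f$ is an irreducible space of square-integrable automorphic forms on $A_PM(\Q)\backslash M(\A)$, and $\nu$ lies in the closed positive chamber of $\fa_P^*$. We require that
\[
I_v=\Ind_P(\Pi\otimes\nu)=X_v\otimes F_v,\qquad X_v=\Ind_P(\pi\otimes\nu),\quad F_v=\Ind_P(\Pi_f\otimes\nu),
\]
has infinitesimal character $\Lambda$. We keep one pair $(M,\Pi\otimes\nu)$ in each conjugacy class and one $P$ for it. We let $\Pi$ run through the summands of a decomposition of its isotypical component, compatible with cuspidal support. Finitely many vertices contribute at each level. The vertex is \emph{cuspidal} if $\Pi$ is.

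Identify a Cartan subalgebra of $\fm$ with $\fh$ so that the parameter of $\pi\otimes\nu$ becomes $\Lambda$. Then $\fa_{P,\C}^*$ becomes a subspace $\fa_v\subset\fh$ depending only on $v$, and $\nu$ becomes the orthogonal projection $\nu_v$ of $\Lambda$ to $\fa_v$. Put $p_v=\dim\fa_v$. Fix a volume form $dz$ on each of these subspaces.

For $z\in\fa_v$ let $I_v(z)=\Ind_P(\Pi\otimes(\nu+z))$, and let $E_v(\phi,z)$ be the Eisenstein series. View $\Sym(\fa_v)$ as the distributions supported at $z=0$. Differentiating the action on $I_v(z)$ makes $\cI_v=I_v\otimes\Sym(\fa_v)$ a $(\fg,K)\times G(\A_f)$-module. The ring $\cO$ acts on it through multiplication by functions of $z$. We write $\cI_v[q]$ for the kernel of $q\in\cO$. The kernel of the maximal ideal is $I_v$.

We use the following results.
\begin{enumerate}
\item[(E1)] The series $E_v(\phi,z)$ is meromorphic and satisfies the functional equations. At a fixed level, a product of roots of $A_P$ clears its poles near $z=0$. It is holomorphic at $0$ if $\nu=0$. See \cite{BL,MW95}.
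\item[(E2)] There is a finite filtration $\sA^{\le t}$ with $\sA^{\le t}/\sA^{<t}=\bigoplus_{|\nu_v|=t}\cI_v$. If $q\ne0$ is a polynomial such that $qE_v(\phi,z)$ is holomorphic at $0$, and $\delta\in\Sym(\fa_v)$, then $\delta(qE_v(\phi,\cdot))$ lies in $\sA^{\le|\nu_v|}$ and has class $q(\phi\otimes\delta)$.
\item[(E3)] Let $\sA_v$ be the span of the forms in (E2). The space $\sA$ is a direct sum over cuspidal supports, $\sA_v$ lies in the summand given by $\Pi\otimes\nu$, and the $\sA_v$ with $v$ cuspidal span $\sA$. See \cite[Theorem 1.4]{FS}.
\end{enumerate}
Statement (E2) is \cite[Theorem 14]{Fr98}, including the fact from its proof that polar coefficients lie in the previous step of the filtration. For the indexing by $|\nu|$ see also \cite[Section 3]{LSun}. The colimits in Franke's theorem are direct sums here, since by regularity no non-trivial Weyl element fixes $\Pi\otimes\nu$.

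\section{The archimedean components}\label{local}
We use Beilinson--Bernstein localization with the conventions of \cite{HMSW}. The roots in a Borel subalgebra are positive. Taking global sections is an exact equivalence from $K$-equivariant $\mathcal D_{-\Lambda}$-modules on the flag variety $\mathcal B$ to $(\fg,K)$-modules with infinitesimal character $-\Lambda$. The next proposition is a change of polarization of the kind studied in \cite[Chapter XI]{KV}.

\begin{prop}\label{standard}
Let $v=(P,\Pi,\nu)$ be a vertex. There are a Borel subalgebra $\fb$, a real $\theta$-stable Cartan subalgebra of $\fb$, which we identify with $\fh$, and a parabolic subalgebra $\fq_v=\fl_v+\fu_v\supset\fb$ with $\theta$-stable Levi factor $\fh\subset\fl_v\subset\fm$, with the following properties.
\begin{enumerate}
\item[(a)] The orbit $K\fb$ is dense in $Y_v=KQ_v\fb$. There is a rank one $K$-equivariant connection $\cL$ on $Y_v$ whose direct image under $j_v\colon Y_v\to\mathcal B$ lies in degree zero, and $X_v^\vee\cong\Gamma(\mathcal B,j_{v+}\cL)$.
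\item[(b)] Put $\fs_v=\fl_v\cap\fs$, and let $\fz_v$ be the intersection of $\fs$ with the centre of $\fl_v$. Then $\fa_v\subset\fz_v$, and $\nu_v$ is the projection of $\Lambda$ to $\fz_v$.
\item[(c)] The group $P$ satisfies the condition
\begin{equation}\label{dagger}
\text{no root $\alpha$ of $\fh$ in $\fn$ has }\alpha<0<\theta\alpha.
\end{equation}
If $P'$ has Levi factor $M$ and satisfies \eqref{dagger}, then $\Ind_{P'}(\pi\otimes\nu)\cong X_v$.
\end{enumerate}
\end{prop}

\begin{proof}
The representation $\pi^\vee$ is unitary, with real regular integral infinitesimal character. By \cite{SR}, its restriction to the identity component is a sum of conjugate Vogan--Zuckerman modules in the good range. In geometric terms \cite{HMSW,Kit}, there is a $\theta$-stable parabolic subalgebra $\fq_M=\fl+\fu_M$ of $\fm$ such that $\pi^\vee$ comes from an irreducible equivariant connection on the closed subvariety $(K\cap M)Q_M\fb_M$ of the flag variety of $M$. The connection has rank one, since Cartan subgroups are abelian. Choose $\fb_M\subset\fq_M$ in the dense orbit, containing a real $\theta$-stable Cartan subalgebra of $\fl$. The parameter of $\pi\otimes\nu$ is
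\[
\Lambda=\Lambda_0+\rho_L+\nu,
\]
where $\Lambda_0$ is orthogonal to the roots of $\fl$. It is both real and unitary, so $\theta\Lambda_0=\Lambda_0$. This gives (b).

Let $\fb$ be the Borel subalgebra for which $\Lambda$ is dominant. A simple coroot of $\fl$ takes the value $1$ on $\Lambda$, so it is simple for $\fg$. Hence $\fq=\fl+\fb$ is parabolic with Levi factor $\fl$, and $\fu$ consists of the roots positive on $\Lambda_0+\nu$. If $\alpha$ is a negative root in $\fn$, then
\[
\langle\Lambda_0+\nu,\theta\alpha\rangle=\langle\Lambda_0-\nu,\alpha\rangle\le\langle\Lambda_0+\nu,\alpha\rangle<0.
\]
This proves \eqref{dagger}. From now on we use only this property of $P$, so the rest of the proof gives both (a) and (c).

Put $\fq'=\fq_M+\fn=\fl+\fu'$, $\fb'=\fb_M+\fn$ and $Y'=KQ'\fb'$. The connection for $\pi^\vee\otimes(-\nu)$ extends equivariantly to a connection $\cL'$ on $Y'$. The variety $Y'$ is closed in the preimage of the affine open orbit $K/(K\cap M)\subset G/P$. Taking sections first along the fibres of $\mathcal B\to G/P$, we get $R\Gamma(j'_+\cL')=\Ind_P(\pi^\vee\otimes(-\nu))$, in degree zero.

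We have $\fu/(\fu\cap\fu')\cong\fu\cap\overline\fn$. For a root vector $\xi$ in this space, \eqref{dagger} gives $\theta\xi\in\fu\cap\fn$, so $\xi+\theta\xi\in\fk\cap\fu$ maps to $\xi$. Thus the orbit of $K\cap U$ through the origin of $U/(U\cap U')$ is open. It is also closed, being a unipotent orbit in an affine variety. Therefore $Q=(K\cap Q)(Q\cap Q')$. Moreover $K\cap Q'\subset Q_M\subset Q$.

Let $\mathrm{pr}$ and $\mathrm{pr}'$ be the maps $G/(B\cap B')\to\mathcal B$ sending the origin to $\fb$ and $\fb'$. By the last paragraph
\[
\mathrm{pr}^{-1}(Y_v)=K\times^{K\cap Q'}(Q\cap Q')/(B\cap B'),
\]
and $\mathrm{pr}'$ maps this isomorphically onto $Y'$. The intertwining functor of Beilinson and Bernstein is $\mathrm{pr}'_+\mathrm{pr}^*$, twisted by a line bundle, and it preserves $R\Gamma$ on $\mathcal D_{-\Lambda}$-modules \cite{BB}, \cite[Chapter 3]{Mil}. Equivariant connections on $Y_v$ and on $Y'$ are both given by characters of $K\cap L$. By base change, the functor therefore sends $j_{v+}\cL$ to $j'_+\cL'$ for a suitable $\cL$. So $R\Gamma(j_{v+}\cL)=X_v^\vee$, which also shows that $j_{v+}\cL$ lies in degree zero. Finally, $\cL$ does not depend on $P$: it is determined by the composition factors of the induced module, and these do not depend on $P$.
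\end{proof}

No submodule of $j_{v+}\cL$ is supported off $Y_v$. Hence $X_v$ has a unique irreducible quotient $J_v$, which occurs once in $X_v$ and determines the orbit $K\fb$. For each isomorphism class $J$ we fix one pair $(\fb,\fh)$. We conjugate by $K$ so that it serves for all $v$ with $J_v\cong J$, and we identify these $J_v$ with $J$.

\begin{cor}\label{nested}
Suppose that $J_v=J_{v'}$ and $\Hom(X_v,X_{v'})\ne0$. Then $Y_v$ is open in $Y_{v'}$, and $\Hom(X_v,X_{v'})$ is spanned by the transpose $\kappa_{v'v}$ of the restriction $j_{v'+}\cL\to j_{v+}\cL$. Moreover $\fs_v\subset\fs_{v'}$ and $\fz_{v'}\subset\fz_v$, and $\nu_{v'}$ is the projection of $\nu_v$ to $\fz_{v'}$.
\end{cor}

\begin{proof}
A non-zero map induces a non-zero scalar on $J$. So it is surjective and unique up to scalars. Thus $j_{v'+}\cL$ is a submodule of $j_{v+}\cL$. The latter is a pull-back from $G/Q_v$, hence so is the former. The set of points where $j_{v'+}\cL$ has a non-zero derived fibre is $Y_{v'}$, so $Y_{v'}$ is a union of fibres of $\mathcal B\to G/Q_v$. It contains $K\fb$, and hence $Y_v$. This proves the first assertions.

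Let $\fq''$ be generated by $\fq_v$ and $\fq_{v'}$. Its Levi factor $\fl''$ is generated by $\fl_v$ and $\fl_{v'}$, so it is $\theta$-stable. We have just seen that $Y_{v'}=KQ''\fb$. Hence $K\cap L''$ acts transitively on the projective variety $L''/(L''\cap Q_{v'})$. The stabilizer is then a parabolic subgroup of $K\cap L''$, with nilradical $\fk\cap\fl''\cap\fu_{v'}$. Comparing dimensions gives $\fl''\cap\fu_{v'}\subset\fk$. The opposite root spaces also lie in $\fk$, so $\fs_v\subset\fl''\cap\fs=\fs_{v'}$. Since $\fz_v$ is the centralizer of $\fs_v$ in $\fh\cap\fs$, we get $\fz_{v'}\subset\fz_v$. The last assertion follows from Proposition~\ref{standard}(b).
\end{proof}

\section{Residues of Eisenstein series}\label{poles}
Let $v=(P,\Pi,\nu)$ and $v'=(P',\Pi',\nu')$ be vertices. We write $v\to v'$ if the following holds after conjugating $v'$. The group $M$ is a maximal proper Levi subgroup of $M'$, and $\nu'$ is the projection of $\nu$. The Eisenstein series on $M'$ attached to $(P\cap M',\Pi,\nu-\nu')$ has a simple pole at $0$, whose residues are square-integrable and have a non-zero component in $\Pi'$. By (E1) this forces $\nu\ne\nu'$.

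\begin{lem}\label{arrow}
If $v\to v'$, then $X_v$ maps onto $X_{v'}$, and $\fa_{v'}=\fa_v\cap\fz_{v'}$.
\end{lem}

\begin{proof}
The residue maps $\Ind_{P\cap M'}^{M'}(\pi\otimes\nu)$ onto $\pi'\otimes\nu'$. By Proposition~\ref{standard} for $M'$, these two modules have the same dense orbit. So the pairs $(\fb,\fh)$ of $v$ and $v'$ are conjugate under $K\cap M'$. Then $P''=(P\cap M')N'$ satisfies \eqref{dagger}, because $P$ and $P'$ do. Hence $X_v\cong\Ind_{P''}(\pi\otimes\nu)$, and this maps onto $X_{v'}$. By Corollary~\ref{nested}, the projection of $\nu_v$ to $\fz_{v'}$ is $\nu_{v'}\ne\nu_v$. So $\fa_v\cap\fz_{v'}$ is a proper subspace of $\fa_v$ that contains the hyperplane $\fa_{v'}$.
\end{proof}

\begin{thm}\label{residues}
\begin{enumerate}
\item[(a)] Near $z=0$ the series $E_v$ has only simple poles. Along a polar hyperplane $H$,
\begin{equation}\label{res}
\operatorname{Res}_H\bigl(E_v(\phi,z)\,dz\bigr)=\sum_{v\to v',\ \fa_{v'}=H}E_{v'}\bigl(R_{v'v}(z)\phi,z\bigr)\,dz,
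\end{equation}
where $R_{v'v}(z)\colon I_v(z)\to I_{v'}(z)$ is an intertwining operator, holomorphic at $z=0$.
\item[(b)] Every vertex is reached from a cuspidal vertex by a chain of arrows.
\item[(c)] The submodules $\sF_p=\sum_{p_v\le p}\sA_v$ filter $\sA$, and $\sF_p/\sF_{p-1}=\bigoplus_{p_v=p}\cI_v$.
\end{enumerate}
\end{thm}

\begin{proof}
We may assume the theorem for all proper Levi subgroups. Then (b) holds for every vertex $v$ with $P\ne G$. If $v_0$ is a cuspidal vertex with the same cuspidal support as such a $v$, then Lemma~\ref{arrow} and Corollary~\ref{nested} give
\begin{equation}\label{chain}
J_v=J_{v_0},\qquad\fa_v=\fa_{v_0}\cap\fz_v.
\end{equation}

\emph{Step 1: the case $p_v=1$.} Fix a level, and let $\mathsf R$ be the span of the polar Laurent coefficients of $E_v$. It is a quotient of $\cI_v[z^m]$ for some $m$, and it lies in $\sA^{<|\nu_v|}$ by (E2). Suppose $\mathsf R\ne0$, and let $t$ be minimal with $\mathsf R\subset\sA^{\le t}$. Take any $v'$ with $|\nu_{v'}|=t$ such that $\mathsf R\to\cI_{v'}$ is non-zero. Then $v$ and $v'$ have the same cuspidal support. Since $\cI_v[z^m]$ and $\cI_{v'}$ are iterated extensions of copies of $X_v$ and $X_{v'}$, we have $\Hom(X_v,X_{v'})\ne0$.

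If $P'\ne G$, then \eqref{chain} and Corollary~\ref{nested} give $0\ne\fa_{v'}\subset\fa_v$. So $\fa_{v'}=\fa_v$ and $\nu_{v'}=\nu_v$, which contradicts $t<|\nu_v|$. Hence $t=0$, only vertices with $P'=G$ occur, and $\mathsf R$ is square-integrable. In particular the Casimir element acts semisimply on $\mathsf R$. Its eigenvalue on $E_v(\phi,z)$ is $\langle\Lambda+z,\Lambda+z\rangle$ plus a constant, and this has non-zero derivative at $0$. So the pole is simple.

\emph{Step 2: formula \eqref{res} with meromorphic operators.} Let $H\subset\fa_v$ be a root hyperplane and $M'\supset M$ the corresponding Levi subgroup. Choose $P'$ with Levi factor $M'$ for which the projection $\nu'$ of $\nu$ is dominant, and put $P''=(P\cap M')N'$. The functional equation expresses $E_v$ through the series for $P''$. The intertwining operator involved is generically regular on $H$, since it involves no root of $M'$. The series for $P''$ is the series for $P'$ applied to a rank one series on $M'$, and the outer sum converges near a non-empty open subset of $H$. Step 1 for $M'$ now shows that the pole along $H$ is at most simple. It also gives \eqref{res}, with $R_{v'v}$ meromorphic on $H$.

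\emph{Step 3: proof of (b) and (c).} For each polar hyperplane choose the linear equation $q_H$ for which $dz=dq_H\wedge dz_H$, and put $q_v=\prod_Hq_H$. Define the equivariant $\cO$-linear surjection
\[
e_v\colon\cI_v\to\sA_v,\qquad\phi\otimes\delta\mapsto\delta(q_vE_v(\phi,\cdot)).
\]
Since $q_v$ is square-free, $\cI_v[q_v]=\sum_H\cI_v[q_H]$. Fix a level and a $K$-type. Let $u\ne0$ be a polynomial on $H$ clearing the denominators of all $q_{v'}^{-1}R_{v'v}$. For $\xi\in\cI_v[q_H]$, formula \eqref{res} gives
\begin{equation}\label{ev}
e_v(u\xi)=\sum_{v'}e_{v'}\bigl(u\,(q_v/q_H)\,q_{v'}^{-1}R_{v'v}\,\xi\bigr).
\end{equation}
Multiplication by $u$ is surjective on $\cI_v[q_H]$. Hence $e_v(\cI_v[q_v])\subset\sum_{v\to v'}\sA_{v'}$.

Choose a linear right inverse $s_v$ of multiplication by $q_v$ on $\cI_v$. By (E2), $\sA=\bigoplus_ve_vs_v(\cI_v)$ as a vector space. By induction on $p_v$, the space $\sA_v$ lies in the sum of the terms indexed by $v$ and by the vertices reached from $v$. With (E3) this proves (b). It also shows that $\sF_p$ is the sum of the terms with $p_v\le p$. This proves (c), the class of $e_v(\xi)$ being $q_v\xi$.

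\emph{Step 4: holomorphy.} Let $p=p_v$ and $\fa_{v'}=H$. Consider the $\cI_{v'}$-component of $e_v\colon\cI_v[q_v]\to\sF_{p-1}/\sF_{p-2}$. By \eqref{ev} it vanishes on $\sum_{H'\ne H}\cI_v[q_{H'}]=\cI_v[q_v/q_H]$. So it has the form
\begin{equation}\label{ext}
\xi\mapsto\widetilde R\bigl((q_v/q_H)\xi\bigr)
\end{equation}
for an $\cO$-linear map $\widetilde R\colon\cI_v[q_H]\to\cI_{v'}$. At a fixed level and $K$-type, such a map is a matrix of formal power series on $H$. By \eqref{ev} it equals $R_{v'v}$. A meromorphic germ that is a formal power series is holomorphic.
\end{proof}

By Lemma~\ref{arrow} and Corollary~\ref{nested}, for $v\to v'$ we can write
\[
R_{v'v}(0)=\kappa_{v'v}\otimes r_{v'v},
\]
with a $G(\A_f)$-map $r_{v'v}\colon F_v\to F_{v'}$. This map can be zero.

\section{Cohomology of local systems}\label{coh}
Now let $G$ be semisimple and simply connected, so that $G(\R)$ and $K$ are connected. Let $V$ be the irreducible representation with highest weight $\lambda$, and take $\Lambda=\lambda+\rho$. Put
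\[
H_c^*(G,V)=\varinjlim_{K_f}H_c^*\bigl(G(\Q)\backslash G(\A)/K_\infty K_f,V\bigr).
\]
Write $C(-)$ for the $(\fg,K)$-cochain complex. By \cite[Theorem 18]{Fr98} and Poincar\'e duality, $H_c^n(G,V)$ is the smooth dual of $H^{\dim\fs-n}C(\sA\otimes V^\vee)$.

\subsection{Compact symmetric spaces}
For a vertex $v$ put $Y_v^\flat=K\backslash KQ_v\subset K\backslash G_\C$. Its codimension $\beta_v$ equals that of $Y_v$ and depends only on $J_v$. The group $K\cap Q_v$ is the product of $K\cap L_v$ and a subgroup of $U_v$. So $Y_v^\flat$ is affine, and it retracts onto the compact symmetric space $Z_v=K\backslash KL_v^c$, where $L_v^c$ is the compact form. The complexified tangent space of $Z_v$ is $\fs_v$.

Removing the twist by $\lambda$ turns $\cL$ into a local system on $Y_v^\flat$, given by a character $\epsilon_v$ of the component group of $K\cap L_v$. Define
\[
\Omega_v^*=\Hom_{K\cap L_v}\Bigl(\bigwedge\nolimits^*\fs_v,\epsilon_v\Bigr),\qquad
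\bO_v^*=\Hom_{K\cap L_v}\Bigl(\bigwedge\nolimits^*(\fs_v/\fa_v),\epsilon_v\Bigr).
\]
Then $\Omega_v=\bO_v\otimes\bigwedge\fa_v$. This is the space of parallel forms on $Z_v$, and it maps isomorphically to $H^*(Z_v,\cL)$. In the situation of Corollary~\ref{nested}, $Z_v$ is totally geodesic in $Z_{v'}$. So we have a restriction map $\res\colon\Omega_{v'}\to\Omega_v$.

\begin{lem}\label{derham}
There is a chain of quasi-isomorphisms between $C(X_v^\vee\otimes V)$ and $\Omega_v[-\beta_v]$ that is strictly natural for the transposes of the maps $\kappa_{v'v}$, which induce $\res$. For $e\in\fa_v$, the connecting map of the self-extension of $X_v^\vee$ dual to $\Ind_P(\pi\otimes(\nu+te))\bmod t^2$ is, up to sign, exterior multiplication by $e$.
\end{lem}

\begin{proof}
Let $X$ have the infinitesimal character of $V^\vee$. Let $TX$ be the summand of $X\otimes V$ with the generalized infinitesimal character of the trivial module. Then $C(TX)\to C(X\otimes V)$ is a quasi-isomorphism. Write $TX=\Gamma(\mathcal B,\mathcal F)$ with $\mathcal F$ an untwisted equivariant $\mathcal D$-module. Pull $\mathcal F$ back to $G_\C$ and descend it to the affine variety $K\backslash G_\C$. Let $\mathrm{DR}$ be the global de Rham complex of the result.

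The group $B$ acts on $\mathrm{DR}$ from the right, and $\mathrm{DR}^B=C(TX)$. The terms of $\mathrm{DR}$ are $B$-acyclic, since $H^{>0}(\mathcal B,\mathcal F)=0$. The connected group $B$ acts trivially on the cohomology of $\mathrm{DR}$ by Cartan's formula, and $H^{>0}(B,\C)=0$. So $C(TX)\to\mathrm{DR}$ is a quasi-isomorphism. For $X=X_v^\vee$ we continue with the quasi-isomorphisms
\[
\mathrm{DR}[\beta_v]\longleftarrow\Omega^*_{\rm alg}(Y_v^\flat,\cL)\longrightarrow\Omega^*_{C^\infty}(Z_v,\cL)\longleftarrow\Omega_v.
\]
The first is the Gysin map. All three commute with restriction from $v'$ to $v$. This proves the first assertion.

An element $e\in\fa_v$ is a character of $\fq_v$ vanishing on $\fk\cap\fq_v$. It defines a closed invariant $1$-form $\omega_e$ on $Y_v^\flat$. Take the direct image of $\cL\otimes\C[t]/t^2$ with connection $\nabla+t\omega_e$, pull it back to $G_\C$ and take $B$-invariant sections. By acyclicity this is a self-extension of $TX_v^\vee$, and its connecting map is multiplication by $\omega_e$. The action of $\fb$ through the connection differs from the derivative of the action of $B$ by $te$. So the infinitesimal character of this extension moves by $\pm te$.

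The translate of the extension in the statement has the same property. After adjusting the sign, the Baer difference of the two has an infinitesimal character. It is therefore an equivariant $\mathcal D$-module extension of $j_{v+}\cL$ by itself. Such an extension splits over $Y_v$, because equivariant connections on $Y_v$ are representations of a finite group. By adjunction it splits on $\mathcal B$.
\end{proof}

\begin{lem}\label{split}
If $v\to v'$, then $\res(\bO_{v'})\subset\bO_v$.
\end{lem}

\begin{proof}
We have $\fa_v=\fa_{v'}\oplus\C a$ with $a=\nu_v-\nu_{v'}$. We must show that $\iota_a\res(\omega)=0$ for $\omega\in\bO_{v'}$. By Corollary~\ref{nested}, $a$ lies in $\fs_{v'}$ and is orthogonal to $\fz_{v'}$. So $a\in[\fl_{v'},\fl_{v'}]$. For a closed invariant form $\omega$ and Killing fields $\xi,\eta$ we have $\iota_{[\xi,\eta]}\omega=d\,\iota_\xi\iota_\eta\omega$. Thus $\iota_a\omega$ is exact on $Z_{v'}$. Its restriction to $Z_v$ is also parallel, because $a$ is central in $\fl_v$. Hence this restriction is zero.
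\end{proof}

\subsection{A finite complex for the cohomology}
Put
\[
\cC^n=\bigoplus_v\bO_v^{\,n-\beta_v-p_v}\otimes F_v^\vee,\qquad d=\sum_{v\to v'}\res\otimes r_{v'v}^\vee.
\]
At each level this is finite-dimensional.

\begin{thm}\label{main}
Let $G$ be a simply connected semisimple group over $\Q$, and $V$ an irreducible algebraic representation of $G_\C$. Then $d^2=0$, and for every $n$ there is an isomorphism of $G(\A_f)$-modules
\[
H_c^n(G,V)\cong H^n(\cC,d).
\]
\end{thm}

\begin{proof}
Regard $\fh$ as the space of linear forms in $\cO$. Let $\sK_i=\sA\otimes\bigwedge^i\fh$ be the Koszul complex, with differential $\partial$, filtered by the subcomplexes $\sF_p\otimes\bigwedge\fh$. The space $\fa_v^\perp$ acts by zero on $\cI_v$. The Koszul complex $\cI_v\otimes\bigwedge\fa_v$ has homology $I_v$, in degree $p_v$. By Theorem~\ref{residues}(c), therefore,
\[
H_i(\mathrm{gr}_p\sK)=0\quad(i<p),\qquad
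\sD_p:=H_p(\mathrm{gr}_p\sK)=\bigoplus_{p_v=p}I_v\,dz.
\]
The connecting maps make $\sD$ a complex, which we filter by degree. Put
\[
\sK'_i=\{x\in\sF_i\sK_i:\partial x\in\sF_{i-1}\sK_{i-1}\}.
\]
Then $\mathrm{gr}_p\sK'$ is the canonical truncation of $\mathrm{gr}_p\sK$ to degrees $\ge p$. So we get maps of filtered complexes of $(\fg,K)\times G(\A_f)$-modules
\begin{equation}\label{zig}
\sA\longrightarrow\sK\longleftarrow\sK'\longrightarrow\sD,
\end{equation}
in which the middle map is a filtered quasi-isomorphism.

We compute the component $I_v\to I_{v'}$ of the differential of $\sD$. By \eqref{ev} it is zero unless $v\to v'$. In that case let $H=\fa_{v'}$ and $p=p_v$. Choose coordinates $y_1=q_H,y_2,\dots,y_p$ on $\fa_v$ with $dz=dy_1\wedge\dots\wedge dy_p$. Given $\phi\in I_v$, choose $\eta\in\cI_v$ with $y_1\eta=\phi$ and $y_i\eta=0$ for $i>1$. Choose $\xi$ with $(q_v/q_H)\xi=\eta$. Then $e_v(\xi)\otimes y_1\wedge\dots\wedge y_p$ lifts $\phi\,dz$. By \eqref{ext}, the $v'$-component of its boundary is $R_{v'v}(0)\phi\otimes y_2\wedge\dots\wedge y_p$. So the differential of $\sD$ is $\sum\kappa_{v'v}\otimes r_{v'v}$.

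Composites of the maps $\kappa$ induce the identity on $J$, so they are non-zero and depend only on their endpoints. Since $\sD$ is a complex, it follows that $\sum_{v'}r_{v''v'}r_{v'v}=0$. Hence $d^2=0$, and we may apply each step of Lemma~\ref{derham} to the whole of $\sD^\vee$. We get a chain of filtered quasi-isomorphisms between $C(\sD^\vee\otimes V)$ and
\[
\widetilde\cC=\bigoplus_v\Omega_v[-\beta_v-p_v]\otimes F_v^\vee,\qquad d=\sum\res\otimes r_{v'v}^\vee.
\]
By Lemma~\ref{split}, $\cC$ is a subcomplex of $\widetilde\cC$. Apply $C(-\otimes V^\vee)$ to \eqref{zig} and dualize. This gives a morphism
\begin{equation}\label{compare}
\cC\longrightarrow\widetilde\cC\longrightarrow C(\sA\otimes V^\vee)^\vee[-\dim\fs]
\end{equation}
in the filtered derived category. It remains to show that it is a quasi-isomorphism on graded pieces.

Fix $v$, and let $W$ be a locally nilpotent $\fa_P$-module. By Shapiro's lemma and Kostant's theorem \cite[III.3.3]{BW}, the complex $C(\Ind_P(\pi\otimes\nu\otimes W)\otimes V^\vee)$ is quasi-isomorphic, naturally in $W$, to the tensor product of a fixed graded vector space with $C^*(\fa_P,W)$. On the $v$-part, \eqref{zig} induces the map
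\[
H^*(\fa_P,\Sym(\fa_v))=\C\longrightarrow H^{p_v}(\fa_P,\C)
\]
given by the Koszul resolution of $\C$, and this is an isomorphism. So the map on the cohomology of the $v$-part is injective, and its image is the common kernel of the connecting maps attached to all $e\in\fa_v$. Dually, by Lemma~\ref{derham}, the second map in \eqref{compare} is surjective on the cohomology of the $v$-part, with kernel $(\fa_v\wedge\Omega_v)\otimes F_v^\vee$. Since $\bO_v$ is a complement of $\fa_v\wedge\Omega_v$, the theorem follows.
\end{proof}

\begin{remark}
For $G=\Sp(2g)$, the invariants of $\cC$ under the principal congruence subgroup of level $N$ compute $H_c^*(\cA_g[N],\V_\lambda)$ as a representation of $\Sp(2g,\Z/N\Z)$. Groups over number fields are covered by restriction of scalars.
\end{remark}

\section{The complex for \texorpdfstring{$\cA_g$}{Ag}}\label{siegel}
Let $G=\Sp(2g)$ and $\Lambda_i=\lambda_i+g+1-i$. All representations in this section have level one, and $L$-functions have no archimedean factor. The role of central values in the residual spectrum of classical groups goes back to M\oe glin \cite{Moe}.

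\subsection{Blocks and links}
Let $\tau$ be a cuspidal representation of $\PGL(n)$ with real infinitesimal character. The $n$ entries of this character are the \emph{weights} of $\tau$. They are symmetric about $0$. An \emph{atom} is a pair $(\tau,s)$, standing for $\tau|\det|^s$. It has \emph{rank} $n$, \emph{exponent} $s$, and \emph{entries} $w+s$, where $w$ runs through the weights.

The \emph{block} $\tau[a,b]$ is the set of atoms $(\tau,s)$ with $s=a,a+1,\dots,b$. It is \emph{outer} if $a>0$. It is \emph{central} if $a=-b$ and $\tau$ is self-dual, orthogonal for $b\in\Z$ and symplectic for $b\notin\Z$.

By \cite{MW89}, the twisted discrete representations of general linear groups correspond to blocks. By \cite[Theorem 1.5.2]{Art}, a discrete representation $\sigma$ of $\Sp(2h)$ has a parameter $\psi_\sigma$. This is a set of central blocks whose atoms give the Satake parameters and the infinitesimal character of $\sigma$ in the standard representation. For $h=0$ it is $1[0,0]$.

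A \emph{support} is a pair $(\Sigma,\sigma)$, where $\Sigma$ is a set of atoms with positive exponents and $\sigma$ is a summand of the cuspidal spectrum of some $\Sp(2h)$. We require that the entries of $\Sigma$, their negatives, and the entries of $\psi_\sigma$ are $0,\pm\Lambda_1,\dots,\pm\Lambda_g$, each occurring once. The supports are the cuspidal vertices of level one, since an exponent $0$ would repeat an entry.

Fix a support. An atom $x=(\tau,s)\in\Sigma$ is a \emph{link} if $x^-=(\tau,s-1)$ lies in $\Sigma$ or in $\psi_\sigma$, or if $s=\frac12$ and $\tau$ is symplectic. Given a set $S$ of links, join each $x\in S$ to $x^-$. A chain that leaves $\Sigma$ is added, together with its mirror image, to the central block of $\tau$, which may have been empty. The other chains are outer blocks. Let $k_\tau(S)\ge0$ be the number of atoms in the central block of $\tau$.

Suppose that one of $\tau,\tau'$ has integral weights and the other does not. We call them \emph{resonant} if
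\[
m(\tau,\tau'):=\operatorname{ord}_{s=1/2}L(s,\tau\times\tau'^\vee)>0.
\]
Central values enter only through the following two definitions.
\begin{itemize}
\item The set $S$ is \emph{admissible} if $k_\tau(\emptyset)<k_{\tau'}(\emptyset)$ implies $k_\tau(S)<k_{\tau'}(S)$ for all resonant self-dual $\tau,\tau'$.
\item Let $x=(\tau,s)\notin S$ be a link, and let $\tau[a,b]$ be the block of $S\cup\{x\}$ containing it. Then $x$ is \emph{obstructed} at $S$ if $S$ has an outer block $\tau'[a',b']$, with $\tau'$ resonant with $\tau$, such that $a<a'\le s-\frac12\le b'<b$.
\end{itemize}

By \cite{AMR}, $\sigma_\infty$ is a Vogan--Zuckerman module. Its Levi subgroup has a factor $\mathrm U(p_w,q_w)$ with $p_w+q_w=k_\tau(\emptyset)$ for each positive weight $w$ of each $\tau$ in $\psi_\sigma$, and one symplectic factor. Put $p_w=q_w=0$ if $\tau$ does not occur in $\psi_\sigma$. Let $L_S$ be the product of the following real groups, where $n$ is the rank of $\tau$ and $e=(k_\tau(S)-k_\tau(\emptyset))/2$.
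\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{c|c|c}
block of $\tau$ & factor & extra factor if $n$ is odd\\\hline
outer, with $d$ atoms & $\GL(d,\C)^{\lfloor n/2\rfloor}$ & $\GL(d,\R)$\\
central & $\prod_{w>0}\mathrm U(p_w+e,q_w+e)$ & $\Sp(k_\tau(S)-1,\R)$
\end{tabular}
\end{center}
Then $L_S$ is a standard real Levi subgroup of $L_{S\cup\{x\}}$. Let $K_S$ be its maximal compact subgroup and $\fs_S$ the Cartan complement. Let $\fa_S$ be spanned by one scalar matrix for each outer block.

For an atom $x=(\tau,s)\in\Sigma$ of odd rank $n$ put
\[
\epsilon_x=s+g+\tfrac{n-1}2+\#\{\text{atoms of odd rank in $\Sigma$ with exponent}>s\}\bmod2.
\]
This is constant on outer blocks. Let $\epsilon$ be the character of $K_S$ that is $\det^{\epsilon_x}$ on each factor $\mathrm O(d)$ and trivial on the others. Put $\bO_S=\Hom_{K_S}(\bigwedge(\fs_S/\fa_S),\epsilon)$.

Finally, order $\Sigma$ by decreasing exponent. This defines a parabolic subgroup $P_0=M_0N_0$. Let $\ell$ be the number of roots in $\fn_0$ that are negative on the infinitesimal character of the inducing representation. Let $\beta(\sigma)$ be the lowest degree in which $\sigma_\infty$ has cohomology, and put
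\[
\beta=\ell+\beta(\sigma)+\sum_{x\in\Sigma}\lfloor\operatorname{rank}(x)^2/4\rfloor.
\]

\begin{thm}\label{Ag}
For all $g$ and $\lambda$ we have $H_c^*(\cA_g,\V_\lambda)\cong\bigoplus_{(\Sigma,\sigma)}H^*(\cC_{\Sigma,\sigma})$, where
\[
\cC_{\Sigma,\sigma}^n=\bigoplus_{S\ \mathrm{admissible}}\bO_S^{\,n-\beta-|\Sigma|+|S|}.
\]
The differential is the sum of the maps $(-1)^{\#\{y\in S\,:\,y>x\}}\res\colon\bO_{S\cup\{x\}}\to\bO_S$, taken over the links $x$ that are not obstructed at $S$.
\end{thm}

\subsection{Constant terms}
Let $v_0$ be the vertex $(\Sigma,\sigma)$, with coordinates $z_x$, $x\in\Sigma$, on $\fa_{v_0}$. Put $z_y=0$ for $y\notin\Sigma$. A \emph{chamber} $w$ is a parabolic subgroup with Levi factor $M_0$. It \emph{inverts} a root of $P_0$ if that root is negative for $w$.

Let $\mu$ be a lowest $K$-type of $J_{v_0}$. It occurs once in the standard module of $J_{v_0}$ \cite{Vog}. Hence the level one highest weight vectors of type $\mu$ form a line in each induced representation below. On these lines the intertwining operator from $P_0$ to $w$ is a meromorphic function $c_w(z)$. It is the constant term of $E_{v_0}$ at $w$.

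We attach a root $z_x-z_y$, an integer $m_\gamma$ and a linear form $z_\gamma$ to each pair $\gamma=(x,y)$ of the following two kinds.
\begin{itemize}
\item A link $x$, with $y=x^-$. Put $m_\gamma=-1$ and $z_\gamma=z_x-z_y$.
\item A \emph{resonant pair}: $x=(\tau,s)\in\Sigma$ and $y=(\tau',s-\frac12)$, where $\tau,\tau'$ are resonant and $y$ lies in $\Sigma$ or is the top atom of a block of $\psi_\sigma$. Put $m_\gamma=m(\tau,\tau')$ and $z_\gamma=\pm(z_x-z_y)$. The sign is $+$ exactly when $\tau$ precedes $\tau'$ in a fixed total order.
\end{itemize}

\begin{lem}\label{cw}
Up to a unit at $z=0$, the function $c_w$ equals $\prod z_\gamma^{m_\gamma}$, the product being over the pairs inverted by $w$.
\end{lem}

\begin{proof}
We first show that the archimedean factor is a unit. Write the inducing representation as a Langlands quotient, and factor the operator into operators of real rank one. Each of them belongs to a set of roots of $\fn_0$ with proportional restrictions to $\fh\cap\fs$. If $\Lambda-\theta\Lambda$ is positive on these roots, the operator converges. It is non-zero on $\mu$, being a factor of the Langlands intertwining operator. Otherwise, by \eqref{dagger}, none of these roots is real. The Plancherel density is then a constant times $\prod_\alpha\langle\Lambda+z,\alpha\rangle$ \cite{HC}, which is a unit. So the product of our operator and the opposite one is a unit. The opposite operator is either a unit by the first case or, if the exponent is zero, the adjoint of ours on the unitary axis. In both cases ours is a unit.

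The finite part is given by the Gindikin--Karpelevich formula. Let $x=(\tau,s)$ and $y=(\tau',s')$. The root $z_x-z_y$ contributes $L(u,\tau\times\tau'^\vee)/L(u+1,\tau\times\tau'^\vee)$ near $u=s-s'$. If $s=s'$ the operator is unitary. Otherwise the order is as stated, by \cite{JS,Sha}. The root $z_x+z_y$ contributes a unit: a pole would need $s=s'=\frac12$ and $\tau'=\tau^\vee$, which repeats an entry. The root $z_x$ contributes, near $u=s$,
\[
\frac{L(2u,\tau,\wedge^2)}{L(2u+1,\tau,\wedge^2)}\prod_{\tau'[-b,b]\in\psi_\sigma}\frac{L(u-b,\tau\times\tau')}{L(u+b+1,\tau\times\tau')}.
\]
The first factor and the factors with $s>b$ have the stated orders. Suppose $s\le b$. Since entries are distinct, we have $|w-w'|>s+b$ for all weights $w$ of $\tau$ and $w'$ of $\tau'$. So $\tau'\ne\tau^\vee$, and the factors $\Gamma_\C(s-b+|w-w'|)$ are finite. By the functional equation, $L(u-b,\tau\times\tau')$ is a unit at $u=s$.
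\end{proof}

Let $\tau,\tau'$ be resonant and self-dual, and suppose that the orthogonal one occurs in $\psi_\sigma$. Let $y_0$ be the top atom of the longer of their two blocks in $\psi_\sigma$. Let $y_1,y_2,\dots$ be the atoms, alternately of the two representations, whose exponents increase from that of $y_0$ in steps of $\frac12$. Let $N$ be maximal such that $y_1,\dots,y_N$ are central for $S$. The resonant pairs of central atoms of $\tau$ and $\tau'$ are then
\[
\gamma_i=(y_i,y_{i-1}),\qquad1\le i\le N.
\]
The set $S$ is admissible exactly when all these numbers $N$ are even. The roots of $\gamma_i$ and $\gamma_{i+1}$ add up to the root of the link $y_{i+1}$, and the root of $\gamma_1$ is a sum of roots of links.

Call a chamber \emph{adapted} to $S$ if it inverts all links in $S$ and, in each such sequence, inverts $\gamma_i$ exactly for $i$ odd. Let $P_S$ be the parabolic subgroup obtained by ordering the outer blocks by decreasing midpoint. Put $h_S=\prod z_\gamma^{m_\gamma}$, the product over the pairs inverted by an adapted chamber contained in $P_S$. It does not depend on that chamber.

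\begin{lem}\label{ct}
The level one vertices reached from $v_0$ correspond bijectively to the admissible sets $S$. For the vertex $v$ of $S$ there is a holomorphic section $\phi_S$ of the above line, with $\phi_S(0)\ne0$, such that the constant term of $E_v(\phi_S,z)$ at $w$ is $(c_w/h_S)|_{\fa_v}$ if $w$ is adapted to $S$, and zero otherwise.
\end{lem}

\begin{proof}
The second assertion holds for $S=\emptyset$. Assume it for an admissible $S$. A residue of $E_v$ is induced from a discrete representation, by Theorem~\ref{residues}. By \cite{Art,JS,MW89}, a pole can therefore only lie on the hyperplane $H$ of a link $x\notin S$. Poles are detected on $\phi_S$, by Lemma~\ref{arrow}, and hence on its constant terms. Put $S'=S\cup\{x\}$. We claim that the constant term at an adapted $w$ has a pole along $H$ exactly when $S'$ is admissible and $w$ is adapted to $S'$.

If $x$ joins two outer blocks, the link is the only pair contributing to the order along $H$, and the claim is clear. Suppose that $x$ joins an outer block $B$ to the centre. Each sequence above grows from length $N$ to some length $N'\ge N$. The new pairs with odd index have their upper atom in $B$. So $P_S$ inverts the new pairs with even index, of which there are $\lfloor(N'-N)/2\rfloor$.

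The chamber $w$ inverts at least one of any two consecutive new pairs, because their sum is a link in $S$. So it inverts at least $\lfloor(N'-N)/2\rfloor$ of them. By Lemma~\ref{cw}, there is a pole exactly when $w$ inverts $x$ and equality holds in every sequence. Suppose $w$ inverts $x$ and $N'>N$. Then $w$ inverts $\gamma_{N+1}$: for $N=0$ its root is a sum of inverted links, and for $N>0$ the pair $\gamma_N$ is not inverted. Equality thus holds exactly when $N'$ is even and the inverted new pairs are those with odd index. This proves the claim.

If $S'$ is admissible, we get a chamber adapted to $S'$ by replacing $P_S$ with its opposite. So the pole does occur. The residue has constant terms $\pm f\cdot(c_w/h_{S'})|_H$ at the chambers adapted to $S'$, where
\begin{equation}\label{f}
f=\Bigl((z_x-z_{x^-})\,(h_{S'}/h_S)\big|_{\fa_v}\Bigr)\Big|_H.
\end{equation}
Define $\phi_{S'}$ by $R_{v'v}\phi_S=\pm f\phi_{S'}$. It has the required constant terms. At an adapted chamber inside $P_{S'}$ the constant term is a unit, so $\phi_{S'}$ is holomorphic and non-zero at $0$. Automorphic forms are determined by their cuspidal constant terms. So the vertex depends only on $S'$, and the representations obtained from different supports are independent. We take them as summands in the decomposition chosen in Section~\ref{aut}.

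Finally, every admissible $S$ is reached through admissible sets. First join the outer links. Then extend the central blocks one after another, in order of decreasing $k_\tau(S)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Ag}]
We apply Theorem~\ref{main}. By Theorem~\ref{residues}(b) and Lemma~\ref{ct}, the level one vertices are the admissible sets of all supports. The level one part of each $F_v$ is a line, which we trivialize using $\phi_S(0)$. Choose the volume forms so that $\bigwedge_{y\in S}d(z_y-z_{y^-})\wedge dz$ does not depend on $S$. Then $r_{v'v}=(-1)^{\#\{y\in S\,:\,y>x\}}f(0)$, with $f$ as in \eqref{f}.

We compute $f$. The only link that $h_{S'}$ contains and $h_S$ does not is $x$. By our choice of signs, all resonant pairs between two given blocks have the same linear form on $\fa_v$. So only the numbers of inverted pairs matter. In particular, the new pairs $\gamma_i$ cancel. It remains to consider an outer block $B'$ of a resonant $\tau'$.

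Replace each block $\tau[a,b]$ by the interval $[a-\frac12,b+\frac12]$. For outer blocks, the number $n(B,B')$ of resonant pairs is twice the length of the intersection of their intervals. It is odd exactly when the interval of $B'$ contains just one endpoint of the interval of $B$. The upper atoms of these pairs lie alternately in $B$ and $B'$, so $P_S$ inverts $\lfloor n(B,B')/2\rfloor$ of them.

Suppose $x=(\tau,s)$ joins outer blocks $B_1$ and $B_2$. The number of inverted pairs increases by one if $n(B_1,B')$ and $n(B_2,B')$ are both odd, and is unchanged otherwise. Suppose instead that $x$ joins $B$ to the centre. Then $P_{S'}$ inverts the pairs with upper atom in $B$. The number increases by one if the interval of $B'$ contains the lower but not the upper endpoint for $B$, and is unchanged otherwise. In both cases it increases exactly when $B'$ contains the exponent $s-\frac12$ and lies inside the joined block. So $f(0)=0$ if $x$ is obstructed, and $f=1$ otherwise.

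By \cite{Speh} and \cite{AMR}, the group $L_v$ has the factors in the table, and its roots join the entries $w+s$ within a block. All these groups have $\fh$ as a maximally split Cartan subalgebra. This determines the signatures and the inclusions.

The number $\beta_v$ and the character $\epsilon_v$ are determined by $v_0$. The character $\epsilon_{v_0}$ is trivial exactly when $X_{v_0}^\vee\otimes V$ has cohomology. Twisting the archimedean component of an atom of odd rank $n$ by the sign character multiplies $\epsilon_{v_0}$ by the sign character of the corresponding $\mathrm O(1)$. For cohomology to occur, $-1\in\GL(n,\R)$ must act on the twisted atom as it does on the Kostant constituent of $H^\ell(\fn_0,V)$. In level one it acts trivially on $\tau_\infty$. If the atom occupies the positions $k+1,\dots,k+n$, it acts on the constituent with parity
\[
ns-\sum_{j=k+1}^{k+n}(g+1-j)\equiv s+g+k+\tfrac{n-1}2\equiv\epsilon_x.
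\]
So $\epsilon_v=\epsilon$. For the twist that has cohomology, the lowest degree is $\beta$ by \cite[III.3.3]{BW}. Hence $\beta_v=\beta$.
\end{proof}

\begin{remark}
As a check, take $g=2$ and $\lambda=(a,a)$. An eigenform $f$ of weight $2a+4$ gives the support $\{(f,\frac12)\}$, with one link and $\beta=2$. If $L(\frac12,f)\ne0$, the complex is $H^*(\mathbb P^1)[-2]\to\C[-3]$ and leaves one class in $H_c^4$. Otherwise the link is inadmissible and we get one class in $H_c^3$. This agrees with \cite[Theorem 2.1]{Pet}.
\end{remark}

\section{Formulas in degree three and in level two}\label{examples}
\subsection{Local systems on \texorpdfstring{$\cA_3$}{A3}}\label{three}
Let $\cN_k$ be the set of normalized cusp eigenforms of weight $k$ on $\SL(2,\Z)$, and $s_k=|\cN_k|$. Let $r_w$ be the number of level one cuspidal representations of $\PGL(3)$ with weights $w,0,-w$. Let $Q_\mu(t)$ be the Poincar\'e polynomial of the cuspidal cohomology of $\V_\mu$ on $\cA_2$ or $\cA_3$. A bracket $[\cdots]$ is $1$ if the condition holds and $0$ otherwise. Put
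\[
\delta_f=[L(\tfrac12,f)\ne0],\qquad\delta_{f,f'}=[L(\tfrac12,f\times\Sym^2f')\ne0].
\]

\begin{thm}\label{A3}
Let $\lambda=(a,b,c)\ne0$ with $a+b+c$ even. Then $\sum_i\dim H_c^i(\cA_3,\V_\lambda)\,t^i$ is the sum of the entries of the following table, in which $M_0$ is the Levi subgroup of the support.
\begin{center}\small
\renewcommand{\arraystretch}{1.45}
\begin{tabular}{c|l}
$M_0$ & contribution\\\hline
$\Sp(6)$ & $Q_{a,b,c}$\\\hline
$\GL(1)\times\Sp(4)$ & $tQ_{b,c}+t^2Q_{a+1,c}+t^3Q_{a+1,b+1}+2[c=0]s_{a+b+6}s_{a-b+2}(t^7-t^6)$\\\hline
$\GL(3)$ & $(t^3+t^4)\bigl([a+c=2b]r_{a-b+1}+([a=2b+c+2]t+[a=b+2c+1]t^2)r_{b+c+3}\bigr)$\\\hline
$\GL(2)\times\Sp(2)$ & $2s_{c+2}s_{a-b+2}t^3+2s_{b+3}(s_{a-c+3}t^4+s_{a+c+5}t^5)+2s_{a+4}s_{b-c+2}t^5$\\
 & $+2\sum_{\cN_{a+b+6}\times\cN_{c+2}}t^{6+[a=b]\delta_{f,f'}}+2\sum_{\cN_{b+c+4}\times\cN_{a+4}}t^{6+[b=c]\delta_{f,f'}}$\\\hline
$\GL(1)^2\times\Sp(2)$ & $2s_{c+2}([a>b,\ a\text{ even}]t^3+[a=b\text{ odd}]t^4)+2s_{b+3}[a\text{ even}]t^4$\\
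 & $+2s_{a+4}([b>c,\ b\text{ odd}]t^5+[b=c\text{ even}]t^6)$\\\hline
$\GL(2)\times\GL(1)$ & $s_{a-b+2}t^{3+[c=0]}+s_{b-c+2}t^3+s_{a-c+3}t^4+s_{a+c+5}t^5$\\
 & $+\sum_{\cN_{b+c+4}}t^{4+[b=c]\delta_f}+\sum_{\cN_{a+b+6}}\Phi_f$\\\hline
$\GL(1)^3$ & $[a>b>c,\text{ all even}]t^{3+[c=0]}+[a=b\text{ odd}]t^{4+[c=0]}+[b=c\text{ odd}]t^4$\\
 & $+[a=b=c]t^6+[b=c=0](t^5+t^7)$
\end{tabular}
\end{center}
Here $\Phi_f=2t^6+t^8$ if $a=b$, $c=0$ and $\delta_f=0$, and $\Phi_f=t^{6+[c=0]+[a=b]\delta_f}$ otherwise.
\end{thm}

\begin{proof}
We list the supports in Theorem~\ref{Ag}. An atom of rank two comes from some $f\in\cN_k$, as follows.
\begin{center}\small
\begin{tabular}{c|cccccc}
entries & $\Lambda_1,\Lambda_2$ & $\Lambda_1,\Lambda_3$ & $\Lambda_2,\Lambda_3$ & $\Lambda_1,-\Lambda_3$ & $\Lambda_2,-\Lambda_3$ & $\Lambda_1,-\Lambda_2$\\\hline
$k$ & $a-b+2$ & $a-c+3$ & $b-c+2$ & $a+c+5$ & $b+c+4$ & $a+b+6$\\
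$\ell$ with $\Sp(2)$ & 0&1&2&2&3&3\\
$\ell$ with $\GL(1)$ & 0&1&0&2&1&3
\end{tabular}
\end{center}
The entries of an atom of rank three form an arithmetic progression. They are $(\Lambda_1,\Lambda_2,\Lambda_3)$, $(\Lambda_1,\Lambda_2,-\Lambda_3)$ or $(\Lambda_1,\Lambda_3,-\Lambda_2)$, with $\ell=0,1,2$, and $\bO_\emptyset$ has Poincar\'e polynomial $1+t$. For $\GL(1)\times\Sp(4)$ with the atom $(1,\Lambda_i)$ we have $\ell=i-1$. For $\GL(1)^2\times\Sp(2)$ with $\sigma$ of weight $\Lambda_i+1$ we have $\ell=3-i$. Each eigenform gives two representations $\sigma$ of $\Sp(2)$. If there is only one atom of odd rank, then $\epsilon$ is trivial, because $a+b+c$ is even.

A support without links contributes $\bO_\emptyset[-\beta-|\Sigma|]$. A single admissible link to the centre adds a factor $\mathbb P^1$, and so raises the degree by one. Such a link occurs for $(f,\frac12)$ when the relevant central value is non-zero. It also occurs for $(1,1)$ when $\psi_\sigma$ contains $1[0,0]$ and $\sigma$ is not of Saito--Kurokawa type; for a cuspidal $\sigma$ of that type the central value vanishes, so the link is inadmissible \cite{Pet}. On $\Sp(4)$ the remaining $\sigma$ with $1[0,0]\in\psi_\sigma$ contribute $2s_{a+b+6}s_{a-b+2}t^3$ to $Q_{a+1,b+1}$ \cite[Theorem 2.1]{Pet}.

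A single link between two atoms of rank one gives an acyclic complex if $\epsilon$ is trivial. Otherwise it gives the Euler class of $\mathrm{SU}(2)/\mathrm{SO}(2)$, in degree $\beta+|\Sigma|+1$.

Three cases have two links. First let $a=b$ and $c=0$. The complex is then the tensor product of two of the above, except for $\Sigma=\{(1,1),(f,\frac12)\}$ with $\delta_f=0$. There $\beta=4$, the set $\{(f,\frac12)\}$ is inadmissible, and $(1,1)$ is obstructed at $\emptyset$. So $\emptyset$ gives $t^6$, and the kernel of $H^*(\mathbb P^1\times\mathbb P^1)\to H^*(\mathbb P^1)$ gives $t^6+t^8$.

In the other two cases $M_0$ is the torus, and the forms of degree zero make up an acyclic complex. For $a=b=c$ there remains the volume form of $\mathrm{SU}(3)/\mathrm{SO}(3)$, which gives $t^6$. For $b=c=0$ there remain the classes of degrees $4$ and $6$ on the Lagrangian Grassmannian of $\C^4$, which give $t^5+t^7$.
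\end{proof}

\begin{remark}
Here are some values of the non-cuspidal part in small weight.
\begin{center}\small
\begin{tabular}{c|cccccccc}
$\lambda$ & $(2,0,0)$ & $(1,1,0)$ & $(2,1,1)$ & $(6,0,0)$ & $(5,1,0)$ & $(4,2,0)$ & $(3,3,0)$ & $(2,2,2)$\\\hline
 & $t^5+t^7$ & $t^5$ & $t^4$ & $t^5+2t^7$ & $t^7$ & $t^4+t^7$ & $t^5+t^8$ & $t^6$
\end{tabular}
\end{center}
At $t=-1$ they agree with the Euler characteristics of \cite{BFG14,Tai}. The row for $\GL(3)$ is invisible in the Euler characteristic. For instance, $\Sym^2\Delta$ contributes to both $H_c^3$ and $H_c^4$ of $\V_{20,10,0}$.
\end{remark}

\subsection{The local systems \texorpdfstring{$\V_{l,0}$ on $\cA_2[2]$}{V(l,0) on A2[2]}}
Let $l>0$ be even. As in \cite{BC}, let $A$ and $B$ be the representations of $\mathfrak S_6=\Sp(4,\Z/2\Z)$ induced from $s[3]$ and $s[2,1]$ on the Klingen parabolic subgroup. Let $T_k$ be induced from $S_k(\Gamma(2))$ on the Siegel parabolic subgroup.

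\begin{cor}
The non-cuspidal part of $H_c^i(\cA_2[2],\V_{l,0})$ is $T_{l+2}\oplus B$ for $i=2$, is $T_{l+4}\oplus A$ for $i=3$, and is zero otherwise.
\end{cor}

\begin{proof}
We apply Theorem~\ref{main}. The Klingen parabolic subgroup has no cuspidal vertices of level two, since $S_2(\Gamma(2))=S_{l+3}(\Gamma(2))=0$. The cuspidal vertices of the Siegel parabolic subgroup have exponent at least $\frac32$, so their Eisenstein series have no pole. They give $T_{l+2}$ and $T_{l+4}$ in degrees $2$ and $3$. The Borel vertex gives $A\oplus B$ in degree $2$. Its only arrow leads to the trivial representation of $\Sp(2)$, which gives $A$ in degrees $1$ and $3$. The differential is the inclusion $A\to A\oplus B$.
\end{proof}

So the Eisenstein Euler characteristic is $T_{l+2}-T_{l+4}+B-A$. This is the formula of \cite[Section 5.2]{BC} at $m=0$, with $S_2(\Gamma(2))$ read as the virtual representation $-s[3]$. In the notation there, this means $d_{1,2}=-1$ and $d_{1,2}+d_{2,2}=d_{4,2}=0$. It supplies the conjectural input to the isotypical dimension formula in weight three.

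\end{document}
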